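# Positivity in the equivariant quantum K-theory of flag varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Schubert structure constants of the torus-equivariant quantum K-theory of every flag variety $G/P$ alternate in sign. This settles the positivity conjecture of Lenart–Maeno, Buch–Mihalcea and Buch–Chaput–Mihalcea–Perrin. The result extends to big quantum K-theory and to the dual basis. We also prove Kumar's positivity conjecture for the K-homology of the affine Grassmannian, and the triple positivity conjectures of Gao–Xiong and Samuel.

## 1. Introduction

Let $G$ be a complex semisimple group, with maximal torus, Borel subgroup and parabolic subgroup $T\subset B\subset P$, and put $X=G/P$. We take $G$ adjoint. The results for isogenous groups and for $GL_n$ follow by extension of scalars.

Let $\Phi^+$ be the set of roots of $B$, with simple roots $\alpha_1,\dots,\alpha_r$. Write $e^\lambda\in\Lambda=K_T(\mathrm{pt})$ for the class of a character $\lambda$. For $w$ in the set $W^P$ of minimal coset representatives, put
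$$X_w=\overline{BwP/P},\qquad X^w=\overline{B^-wP/P},\qquad \mathcal O_w=[\mathcal O_{X_w}],\qquad \mathcal O^w=[\mathcal O_{X^w}].$$
Then $\dim X_w=\operatorname{codim}X^w=\ell(w)$. For a curve class $d$, put $|d|=\int_dc_1(T_X)$. In the quantum K-theory ring $QK_T(X)$ of Givental and Lee [Gi2, Lee], write
$$\mathcal O^u\star\mathcal O^v=\sum_{w,d}N_{u,v}^{w,d}\,q^d\,\mathcal O^w,\qquad N_{u,v}^{w,d}\in\Lambda .$$

Rimányi, Tarasov and Varchenko [RTV] proposed presentations of the quantum K-theory of type A flag varieties and their cotangent bundles, and began the associated Schubert calculus. Presentations have since been proved for the flag varieties [HK] and for the quasimap theory of their cotangent bundles [KPSZ]. They do not reveal the signs of the structure constants, which are the subject of a central conjecture.

**Positivity conjecture** ([LM, BM]; in this generality [BCMP1, Conjecture 2.2])**.**
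$$(-1)^{\ell(w)+|d|-\ell(u)-\ell(v)}N_{u,v}^{w,d}\in\mathbb Z_{\ge0}[e^{-\alpha_1}-1,\dots,e^{-\alpha_r}-1].$$

### Previous results

- For $d=0$, the conjecture is a theorem of Brion [Br] non-equivariantly, and of Anderson–Griffeth–Miller [AGM] equivariantly.
- The cohomological analogues are due to Graham [Gr] and Mihalcea [Mi].
- The non-equivariant quantum statement was known for minuscule varieties and quadrics [BCMP2], incidence varieties [Xu], and symplectic Grassmannians of lines [BPX].
- Equivariant results covered special spaces or special factors. They include projective spaces [BM], Chevalley formulas [BCMP1, LNS], and recent Pieri formulas in type A [FGLX, NNS, Sam].

To our knowledge, the equivariant conjecture was open even for Grassmannians, and the non-equivariant one even for complete flags in type A; see [FGLX, §1].

### New results

For a list $\Psi=(\beta_1,\dots,\beta_k)$ of characters of $T$, let $\mathcal P(\Psi)\subset\Lambda$ be the set of finite sums of terms
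$$e^{-\mu}\prod_{j\in K}(e^{-\beta_j}-1),\tag{1}$$
where $K\subset\{1,\dots,k\}$ and $\mu$ is a character of the form $\sum_{j\notin K}b_j\beta_j$ with $0\le b_j<1$.

If the $\beta_j$ are positive roots, then $\mu$ is a nonnegative integer combination of simple roots. Hence
$$\mathcal P(\Psi)\subset\mathbb Z_{\ge0}[e^{-\alpha_1}-1,\dots,e^{-\alpha_r}-1].\tag{2}$$
If the $\beta_j$ are roots of type A, they form a totally unimodular matrix, so $\mu$ is the sum of a sublist of $(\beta_j)_{j\notin K}$. Every element of $\mathcal P(\Psi)$ is then a sum of square-free monomials in the $e^{-\beta_j}-1$.

**Theorem 1.** *The positivity conjecture holds for every $G/P$. More precisely,*
$$(-1)^{\ell(w)+|d|-\ell(u)-\ell(v)}N_{u,v}^{w,d}\in\mathcal P(\Phi^+).$$

The big quantum product $\star_t$, recalled in §2, depends on $t=\sum_ut_u\mathcal O^u$. Define constants, symmetric in $u_3,\dots,u_n$, by
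$$\mathcal O^{u_1}\star_t\mathcal O^{u_2}=\sum_{n\ge2}\ \sum_{w,d,u_3,\dots,u_n}N^{w,d}_{u_1,\dots,u_n}\,q^d\,\frac{t_{u_3}\cdots t_{u_n}}{(n-2)!}\,\mathcal O^w .$$
Let $\{\Xi^u\}$ be the basis dual to $\{\mathcal O_u\}$ under the quantum pairing. Define $\widetilde N^{w,d}_{u_1,\dots,u_n}$ in the same way, by expanding $\Xi^{u_1}\star_t\Xi^{u_2}$ in the $\Xi^w$.

**Theorem 2.** *Put $m=\ell(w)+|d|+n-2-\sum_i\ell(u_i)$. Then $(-1)^mN^{w,d}_{u_1,\dots,u_n}$ and $(-1)^m\widetilde N^{w,d}_{u_1,\dots,u_n}$ lie in $\mathcal P(\Psi)$, where $\Psi$ consists of $n-1$ copies of $\Phi^+$.*

Theorem 1 is the case $n=2$ of the first assertion.

**Corollary 3** (Kumar's conjecture [Ku])**.** *Consider the affine Grassmannian of a simply connected simple group. Let $\mathcal O_x$ be its Schubert classes for the Iwahori subgroup over $B$, and write the equivariant Pontryagin product as $\mathcal O_x\cdot\mathcal O_y=\sum_z b_{x,y}^z\mathcal O_z$. Then*
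$$(-1)^{\ell(x)+\ell(y)-\ell(z)}b^z_{x,y}\in\mathbb Z_{\ge0}[e^{\alpha_1}-1,\dots,e^{\alpha_r}-1].$$

Finally, let $\mathfrak G^q_w(x;y)$, $w\in S_\infty$, be the quantum double Grothendieck polynomials in the conventions of [Sam], with deformation parameter $\mathsf b$. Write
$$\mathfrak G^q_u(x;y)\,\mathfrak G^q_v(x;z)=\sum_{w,d}C^{w,d}_{u,v}(y,z;\mathsf b)\,q^d\,\mathfrak G^q_w(x;y).\tag{3}$$

**Theorem 4.** *Each $C_{u,v}^{w,d}$ is a $\mathbb Z_{\ge0}[\mathsf b]$-linear combination of square-free monomials in the quantities $(z_j-y_i)/(1+\mathsf by_i)$.*

This proves Samuel's conjecture [Sam, Conjecture 3.23] and, at $q=0$, that of Gao and Xiong [GX, Conjecture 2.12].

### Method

As in [Br, AGM], we write a structure constant as the Euler characteristic of the ideal sheaf of a boundary divisor and apply Kawamata–Viehweg vanishing. In the quantum case the boundary has an extra part, consisting of certain reducible curves.

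The main observation is that this extra part and the Schubert boundary together support a nef and big divisor, pulled back from Givental's space of quasimaps (§3). The second new ingredient is an equivariant positivity criterion (§4), proved with Saito's $V$-filtration. It replaces the mixing spaces of [AGM] and gives the sharper form (1). For a square-free refinement in cohomology, see [An].

## 2. Structure constants as Euler characteristics

All Euler characteristics are $T$-equivariant. For $n\ge2$, let $M=\overline{\mathcal M}_{0,n+1}(X,d)$ be the stack of stable maps $f:(C,p_0,\dots,p_n)\to X$. It is a smooth proper Deligne–Mumford stack of dimension $\dim X+|d|+n-2$, with projective coarse space. The maps with reducible domain form a normal crossing divisor $\partial M$ [FP]. Points outside $\partial M$ have no nontrivial automorphisms. Each evaluation map $\mathrm{ev}_i:M\to X$ is $G$-equivariant, hence flat.

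Define
$$\langle\!\langle a_1,\dots,a_s\rangle\!\rangle=\sum_{d,l}\frac{q^d}{l!}\,\chi\Big(\overline{\mathcal M}_{0,s+l}(X,d),\ \prod_{i\le s}\mathrm{ev}_i^*a_i\prod_{i>s}\mathrm{ev}_i^*t\Big),$$
omitting unstable terms. The quantum pairing $g$ and the big quantum product are given by
$$g(a,b)=\chi(X,ab)+\langle\!\langle a,b\rangle\!\rangle,\qquad g(a\star_tb,c)=\langle\!\langle a,b,c\rangle\!\rangle .$$
The small product $\star$ is the specialization $t=0$.

Define an operator $A$ by $\chi(X,A(a)\,b)=\langle\!\langle a,b\rangle\!\rangle$, and put $R=(1+A)^{-1}=\sum_{l\ge0}(-A)^l$. Then $g(Ra,b)=\chi(X,ab)$. Let $\xi_w$ and $\xi^w$ be the classical dual bases:
$$\chi(X,\mathcal O^u\xi_w)=\chi(X,\mathcal O_u\xi^w)=\delta_{u,w}.$$
Then $\Xi^w=R\xi^w$, and the coefficient of $\mathcal O^w$ in $a\star_tb$ is $\langle\!\langle R\xi_w,a,b\rangle\!\rangle$.

Each domain $C$ has a unique *central component* $C_0$, on which $p_0,p_1,p_2$ project to three distinct points. For $i\in\{0,1,2\}$, let $D_i\subset M$ be the reduced divisor where $p_i\notin C_0$. For $I\subset\{0,1,2\}$, put $D_I=\sum_{i\in I}D_i$ and
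$$\langle a_0,\dots,a_n\rangle^I_d=\chi\Big(M,\ \mathcal O(-D_I)\prod_{i=0}^n\mathrm{ev}_i^*a_i\Big).$$

The next lemma is the inclusion–exclusion argument of Givental and Lee.

**Lemma 5.** *We have*
$$N^{w,d}_{u_1,\dots,u_n}=\langle\xi_w,\mathcal O^{u_1},\dots,\mathcal O^{u_n}\rangle_d^{\{0\}},\qquad
\widetilde N^{w,d}_{u_1,\dots,u_n}=\langle\mathcal O_w,\xi^{u_1},\xi^{u_2},\mathcal O^{u_3},\dots,\mathcal O^{u_n}\rangle_d^{\{1,2\}}.$$

*Proof.* A node separating $p_i$ from $C_0$ has a *type* $(i,J,d')$: it cuts off a subcurve of degree $d'$ with markings $\{i\}\cup J$, where $J\subset\{3,\dots,n\}$. For fixed $i$ these nodes lie along a chain. By stability, the pairs $(J,d')$ are different from $(\varnothing,0)$ and strictly increase towards $C_0$. So a stable map has at most one node of each type.

Each type therefore defines a smooth divisor, and $D_I$ is the transverse union of these divisors for $i\in I$. Consequently
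$$[\mathcal O(-D_I)]=\sum_\Sigma(-1)^{|\Sigma|}[\mathcal O_{D(\Sigma)}],$$
where $\Sigma$ runs over sets of such types and $D(\Sigma)$ is the corresponding intersection.

If $D(\Sigma)$ is nonempty, the types in $\Sigma$ with first entry $i$ form a chain, of length $l_i$ say. Then $D(\Sigma)$ is a fibre product over copies of $X$. It has one central space of stable maps with three distinguished markings. At the $i$-th of these is attached a chain of $l_i$ spaces with two distinguished markings each. The degree and the markings $3,\dots,n$ are distributed among the factors in a stable way.

Insert $t$ at the markings $3,\dots,n$ and sum over all distributions. By flat base change, a chain of length $l_i$ acts on $a_i$ as $A^{l_i}$. Summing over the $l_i$ with signs gives
$$\sum_{n,d}\frac{q^d}{(n-2)!}\langle a_0,a_1,a_2,t,\dots,t\rangle_d^I=\langle\!\langle a_0',a_1',a_2'\rangle\!\rangle,$$
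where $a_i'=Ra_i$ for $i\in I$, and $a_i'=a_i$ otherwise. Both formulas follow. ∎

We also need standard facts about Schubert varieties [BK]. They have rational singularities. A reduced word $w=s_1\cdots s_l$ gives a $B$-equivariant Bott–Samelson resolution $\varphi:Y\to X_w$. It is an isomorphism over the open cell, whose complement $\partial X_w$ has as preimage a simple normal crossing divisor $E$. We have
$$\varphi_*[\mathcal O_Y]=\mathcal O_w,\qquad\varphi_*[\mathcal O_Y(-E)]=\xi_w.\tag{4}$$

To check the second identity, work first on $G/B$ with the Demazure operators $\partial_s$. Inclusion–exclusion over subwords gives
$$\varphi_*[\mathcal O_Y(-E)]=(\partial_{s_l}-1)\cdots(\partial_{s_1}-1)\mathcal O_e .$$
The operator $\partial_s-1$ is self-adjoint. It sends $\mathcal O^u$ to $\mathcal O^{us}-\mathcal O^u$ if $us<u$, and to $0$ otherwise. By induction on $l$, the displayed class pairs with $\mathcal O^u$ to give $\delta_{u,w}$. The projection formula then gives (4) on $G/P$.

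Fix an embedding $X\subset\mathbb P(L)$ as the orbit of the highest weight line in an irreducible $G$-module $L$ of highest weight $\lambda$. The coordinate $\sigma_w\in L^*$ of the extremal weight $w\lambda$ vanishes on $X_w$ exactly along $\partial X_w$. So, as sets,
$$E=\varphi^{-1}\{\sigma_w=0\}.\tag{5}$$
Translation by the longest element of $W$ gives $B^-$-equivariant resolutions of the $X^w$. They satisfy (5), and (4) with $\mathcal O^w$ and $\xi^w$.

## 3. An equation for the boundary

Let $e$ be the degree of the class $d$ in $\mathbb P(L)$. Put
$$Q=\mathbb P\big(L\otimes H^0(\mathbb P^1,\mathcal O(e))\big)\times(\mathbb P^1)^{n-2},\qquad\mathcal O_Q(1)=\mathcal O(1,\dots,1).$$

**Lemma 6.** *There is a morphism $\kappa:M\to Q$, injective on $M\setminus\partial M$, with the following property. For $i\in\{0,1,2\}$ and $\sigma\in L^*$ there is a section $s_i(\sigma)$ of $\mathcal O_Q(1)$, linear in $\sigma$, such that, as sets,*
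$$\{\kappa^*s_i(\sigma)=0\}=D_i\cup\mathrm{ev}_i^{-1}\{\sigma=0\}.$$

*Proof.* Stabilization with respect to $p_0,p_1,p_2$ maps the universal curve to $\overline{\mathcal M}_{0,4}=\mathbb P^1$. The resulting map $\rho:C\to\mathbb P^1$ is an isomorphism on $C_0$ and contracts the trees attached to $C_0$. It sends $p_0,p_1,p_2$ to three fixed distinct points $\zeta_0,\zeta_1,\zeta_2$.

Represent $f|_{C_0}$ by an $L$-valued binary form without zeros. For each tree, of degree $e'$ and attached at $\zeta\in\mathbb P^1$, multiply this form by the $e'$-th power of a linear form vanishing at $\zeta$. We obtain a form $\hat f$ of degree $e$, defined up to a scalar.

Givental's contraction theorem ([Gi1]; see [LLY, Lemma 2.6]) says that this rule defines a morphism
$$\overline{\mathcal M}_{0,0}\big(\mathbb P(L)\times\mathbb P^1,(e,1)\big)\to\mathbb P\big(L\otimes H^0(\mathbb P^1,\mathcal O(e))\big).$$
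Apply it to the stabilization of $(f,\rho)$, and set
$$\kappa(f)=(\hat f,\rho(p_3),\dots,\rho(p_n)).$$
If $C$ is irreducible, these data determine the marked map.

Let $l_i$ be a linear form on $\mathbb P^1$ vanishing at $\zeta_i$, and put
$$s_i(\sigma)=\sigma\big(\hat f(\zeta_i)\big)\prod_{j=3}^nl_i(\rho(p_j)).$$

Suppose $p_i\notin C_0$. Then $p_i$ lies on a tree attached at $\zeta_i$. By stability, this tree has positive degree or carries some $p_j$ with $j\ge3$. In the first case $\hat f(\zeta_i)=0$, and in the second $l_i(\rho(p_j))=0$. So the section vanishes on $D_i$.

Suppose $p_i\in C_0$. Then no tree is attached at $\zeta_i$ and no other marking maps to $\zeta_i$. The vector $\hat f(\zeta_i)$ is nonzero and represents $f(p_i)$. So the section vanishes exactly when $\sigma$ vanishes at $f(p_i)$. ∎

## 4. A positivity criterion

Let $S$ be a $T$-module with weights $\Psi=(\beta_1,\dots,\beta_k)$. Its coordinate functions $x_j$ have weights $-\beta_j$. We identify $K_T(S)$ with $\Lambda$ by derived restriction to the origin. Thus $[\mathcal O_{\{x_j=0\}}]=1-e^{-\beta_j}$ and $[\omega_S]=e^{-\sum\beta_j}$.

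### The lowest piece of the Hodge filtration

We use right $\mathcal D$-modules. Say that a filtered $\mathcal D_S$-module $(\mathcal M,F)$ is *of Hodge type* if it is a direct summand of one underlying an algebraic mixed Hodge module. Each $F_p\mathcal M$ is then a coherent $\mathcal O_S$-module. We need three facts from Saito's theory ([Sa1, §§3.1–3.2], [Sa2, §§2–4]; see also [Sch]).

**(H1)** Let $\pi:Y\to S$ be projective, with $Y$ smooth of dimension $N$, and let $E\subset Y$ be a reduced simple normal crossing divisor. Then $\mathcal M=\mathcal H^0\pi_+\omega_Y(*E)$ is of Hodge type. By strictness of the direct image,
$$F_{-N-1}\mathcal M=0,\qquad F_{-N}\mathcal M=\pi_*\omega_Y(E).$$

**(H2)** A module of Hodge type has a canonical Kashiwara–Malgrange filtration $(V_a)_{a\in\mathbb Q}$ along a coordinate hyperplane $\{x=0\}$. It is an increasing, exhaustive, discrete filtration by $\mathcal O_S$-submodules. It satisfies $V_ax\subset V_{a-1}$ and $V_a\partial_x\subset V_{a+1}$, and $x\partial_x-a$ is nilpotent on $\mathrm{gr}_a=V_a/V_{<a}$. For the induced filtrations $F$,
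$$x:F_pV_a\to F_pV_{a-1}\ \text{ is bijective for }a<0,$$
$$\partial_x:F_p\,\mathrm{gr}_a\to F_{p+1}\,\mathrm{gr}_{a+1}\ \text{ is surjective for }a>-1.$$

**(H3)** For $-1\le a\le0$, the filtered module $(\mathrm{gr}_a,F)$ is of Hodge type on the hyperplane. Up to a shift of $F$, these are the summands of the nearby and vanishing cycles.

Suppose $T$ acts algebraically on $\mathcal M$, preserving $F$ and compatibly with its action on $\mathcal D_S$. For $h\in\operatorname{Lie}T$, the operator
$$\delta_h(\eta)=h\cdot\eta-\eta\cdot\sum_j\beta_j(h)\,x_j\partial_j$$
is $\mathcal D_S$-linear. Say that the action has *exponent* $\nu\in(\operatorname{Lie}T)^*$ if every $\delta_h-\nu(h)$ is nilpotent. An equivariant $\mathcal D$-module in the usual sense, such as $\omega_S$, has $\delta_h=0$.

**Lemma 7.** *Let $(\mathcal M,F)$ be of Hodge type, with a $T$-action of exponent $\nu$. If $F_{p-1}\mathcal M=0$, then $[F_p\mathcal M]\in\Lambda$ is a finite sum of terms*
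$$e^{\gamma}\prod_{j\in K}(1-e^{-\beta_j}),$$
*where $K\subset\{1,\dots,k\}$ and $\gamma$ is a character of the form $\nu+\sum_{j\notin K}a_j\beta_j$ with $-1\le a_j<0$.*

*Proof.* We use induction on $k$. If $k=0$, then $F_p\mathcal M$ is a finite-dimensional $T$-module all of whose weights equal $\nu$.

For $k>0$, put $x=x_k$, $S'=\{x=0\}$ and $\mathcal F=F_p\mathcal M$. For $a>0$, (H2) gives
$$F_p\,\mathrm{gr}_a=(F_{p-1}\,\mathrm{gr}_{a-1})\,\partial_x=0.$$
Hence $\mathcal F\subset V_0$. The $V$-filtration is canonical, so it is $T$-stable. With $\mathcal F'=\mathcal F\cap V_{<0}$ we obtain an equivariant exact sequence
$$0\to\mathcal F'\to\mathcal F\to F_p\,\mathrm{gr}_0\to0 .$$
The quotient is killed by $x$. By (H2), $x$ is injective on $\mathcal F'$ and $\mathcal F'x=\mathcal F\cap V_{<-1}$. So the derived restriction of $\mathcal F'$ to $S'$ is $\mathcal F'/\mathcal F'x$, which is filtered by the $F_p\,\mathrm{gr}_a$ with $-1\le a<0$. Therefore
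$$[\mathcal F]=\sum_{-1\le a<0}[F_p\,\mathrm{gr}_a]+(1-e^{-\beta_k})[F_p\,\mathrm{gr}_0],\tag{6}$$
where the classes on the right are taken in $K_T(S')=\Lambda$.

On the $\mathcal D_{S'}$-module $\mathrm{gr}_a$, the operator defining the exponent is $\delta_h+\beta_k(h)\,x\partial_x$. Its two summands commute, so $\mathrm{gr}_a$ has exponent $\nu+a\beta_k$. Also $F_{p-1}\,\mathrm{gr}_a=0$. By (H3), the induction hypothesis applies to each term of (6). ∎

### The criterion

**Proposition 8.** *Let $\mathcal Z$ be a smooth Deligne–Mumford stack of pure dimension $k+m$, with a $T$-action and generically trivial stabilizers. Let $\pi:\mathcal Z\to S$ be proper and equivariant, with coarse space $Z$ projective over $S$. Let $\Delta\subset\mathcal Z$ be a $T$-stable reduced normal crossing divisor, with reduced image $\Delta_Z\subset Z$.*

*Suppose $\Delta_Z$ is the support of an effective Cartier divisor $H$ that is nef and big over $S$ on every component of $Z$. Then*
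$$(-1)^m[R\pi_*\mathcal O_{\mathcal Z}(-\Delta)]\in\mathcal P(\Psi).$$
*If $\Psi$ lies in an open half-space, only terms (1) with $|K|\ge-m$ occur.*

*Proof.* We may assume $Z$ is connected. Let $p:\mathcal Z\to Z$ be the coarse moduli map; the functor $p_*$ is exact. Étale locally, $Z=U/\Gamma$, with $U$ smooth and $\Gamma$ a finite group acting generically freely. In particular $Z$ is normal, Cohen–Macaulay and $\mathbb Q$-factorial. Put $\mathcal F=\pi_*\omega_{\mathcal Z}(\Delta)$.

*Step 1: vanishing.* We have $p_*\omega_{\mathcal Z}(\Delta)=\mathcal O_Z(K_Z+\Delta_Z)$. Indeed, both sheaves are reflexive. In codimension one the quotient map has the form $y\mapsto z=y^c$. There the invariant regular forms are generated by $dz$, and the invariant logarithmic forms by $dz/z$.

For small rational $\varepsilon>0$, the divisor $\Delta_Z-\varepsilon H$ is effective. The pullback of $K_Z+\Delta_Z-\varepsilon H$ to $U$ is
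$$K_U+(\Delta_U-\varepsilon H_U)-R_U,$$
where $R_U\ge0$ is the part of the ramification divisor not contained in $\Delta_U$. The divisor $\Delta_U-\varepsilon H_U$ has normal crossings and coefficients less than $1$. Being klt is invariant under finite crepant pullback [KM, Proposition 5.20], so $(Z,\Delta_Z-\varepsilon H)$ is klt.

We use relative Kawamata–Viehweg vanishing [KMM, Theorem 1-2-5 and Remark 1-2-6]. It says that if $(Z,\Delta')$ is klt and $D$ is a $\mathbb Q$-Cartier integral divisor with $D-K_Z-\Delta'$ nef and big over $S$, then $\mathcal O_Z(D)$ has no higher direct images on $S$. Taking $D=K_Z+\Delta_Z$ and $\Delta'=\Delta_Z-\varepsilon H$ gives
$$R\pi_*\omega_{\mathcal Z}(\Delta)=\mathcal F .$$

*Step 2: duality.* Taking invariants in duality for the finite maps $U\to U/\Gamma$ gives
$$R\mathcal Hom(p_*\mathcal O_{\mathcal Z}(-\Delta),\omega_Z)=p_*\omega_{\mathcal Z}(\Delta).$$
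Let $\vee$ denote the involution $e^\lambda\mapsto e^{-\lambda}$ of $\Lambda$. Grothendieck duality for $Z\to S$ and Step 1 yield
$$(-1)^m[R\pi_*\mathcal O_{\mathcal Z}(-\Delta)]=e^{-\sum\beta_j}\,[\mathcal F]^\vee.\tag{7}$$

*Step 3: passing to a smooth variety.* Choose an equivariant projective resolution $\psi:Y\to Z$ such that $E=(\psi^*H)_{\rm red}$ has simple normal crossings. We claim that
$$\psi_*\omega_Y(E)=p_*\omega_{\mathcal Z}(\Delta)$$
as sheaves of rational top forms.

Let $s$ be a local equation of $H$. On $Y$, and on each chart $U$, a rational top form $\eta$ has at most logarithmic poles along $\{s=0\}$ and no other poles exactly when $|s|^{\epsilon}|\eta|^2$ is locally integrable for every $\epsilon>0$. By change of variables, this condition is unchanged under proper, generically finite surjections. This proves the claim.

*Step 4: positivity.* By Step 3 and (H1), $\mathcal F=F_{-k-m}\mathcal M$ and $F_{-k-m-1}\mathcal M=0$, where $\mathcal M$ is the zeroth direct image of $\omega_Y(*E)$ on $S$. Direct images of equivariant $\mathcal D$-modules are equivariant, so $\mathcal M$ has exponent $0$. By Lemma 7, the right side of (7) is a sum of terms
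$$e^{-\sum_{j\notin K}(1+a_j)\beta_j}\prod_{j\in K}(e^{-\beta_j}-1),\qquad 0\le1+a_j<1 .$$
These have the form (1).

Finally, the support of $\mathcal F$ has codimension at least $-m$. So $[\mathcal F]$, viewed as a function on $T$, vanishes to order at least $-m$ at the identity. The terms with smallest $|K|$ have leading parts $(-1)^{|K|}\prod_{j\in K}\beta_j$. These cannot cancel if $\Psi$ lies in an open half-space. Hence $|K|\ge-m$. ∎

## 5. Families of Gromov–Witten varieties

Fix $n\ge2$, a degree $d$, and a nonempty set $I\subset\{0,1,2\}$. For each $i=0,\dots,n$, suppose we are given:

- a connected subgroup $G_i\subset G$ containing $T$;
- a smooth projective $G_i$-variety $Y_i$ with a $G_i$-stable simple normal crossing divisor $E_i$;
- a $G_i$-equivariant map $\varphi_i:Y_i\to X$ that is injective on $Y_i\setminus E_i$;
- a set $\Psi_i$ of roots.

Let $\Psi$ be the concatenation of the $\Psi_i$. Put $a_i=\varphi_{i*}[\mathcal O(-E_i)]$ for $i\in I$, and $a_i=\varphi_{i*}[\mathcal O]$ otherwise. Put
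$$m=\dim M-\sum_{i=0}^n(\dim X-\dim Y_i).$$

**Proposition 9.** *Assume that:*

(a) *for each $i\in I$, there is $\sigma_i\in L^*$ with $E_i=\varphi_i^{-1}\{\sigma_i=0\}$ as sets;*

(b) *for each root $\beta$ of $G$, there is at most one $i$ such that $\beta$ is neither a root of $G_i$ nor in $\Psi_i$;*

(c) *$\Psi$ lies in an open half-space.*

*Then $(-1)^m\langle a_0,\dots,a_n\rangle_d^I\in\mathcal P(\Psi)$, with $|K|\ge-m$ in every term.*

*Proof.* Let $S_i=\bigoplus_{\beta\in\Psi_i}\mathfrak g_\beta$ and $S=\bigoplus_iS_i$. For $v\in S$, put $g_i(v)=\prod_{\beta\in\Psi_i}\exp(v_{i,\beta})$, with the factors in a fixed order. Let $\mathcal W=S\times M\times\prod_iY_i$. It carries the normal crossing divisor $\Theta=\partial M+\sum_iE_i$, where pullbacks are understood. Consider the $T$-equivariant map
$$\theta:\mathcal W\to X^{n+1}\times X^{n+1},\qquad (v,f,y)\mapsto\Big(\big(f(p_i)\big)_i,\ \big(g_i(v)\varphi_i(y_i)\big)_i\Big).$$
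Let $\mathcal Z$ be the preimage of the diagonal, and let $\pi:\mathcal Z\to S$ be the projection. It is proper, and the coarse space $Z$ is projective over $S$.

*Transversality.* We claim that at every point of $\mathcal Z$, the logarithmic tangent space $T_{\mathcal W}(-\log\Theta)$ surjects onto the normal space $\bigoplus_iT_{f(p_i)}X$ of the diagonal.

First take a point with $v=0$. The normal space is a quotient of $\mathfrak g^{n+1}$. The actions of $G$ on $M$ and of $G_i$ on $Y_i$ give logarithmic vector fields. Together with the directions in $S$, they span the image of
$$\mathfrak g_{\rm diag}+\bigoplus_{i=0}^n(\operatorname{Lie}G_i+S_i)\subset\mathfrak g^{n+1}.$$
This subspace is all of $\mathfrak g^{n+1}$. In weight zero this holds because every $G_i$ contains $T$, and in weight $\beta$ it holds by (b).

The locus where surjectivity fails is closed and $T$-stable. Its image in $S$ is therefore closed, $T$-stable, and misses $0$. By (c), a one-parameter subgroup contracts $S$ to $0$. So the image is empty, which proves the claim.

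It follows that $\mathcal Z$ is empty or smooth of pure dimension $\dim S+m$, and that $\Theta|_{\mathcal Z}$ is a reduced normal crossing divisor. In particular $\mathcal Z\setminus\Theta$ is dense, so stabilizers are generically trivial. Put
$$\Delta=\Big(D_I+\sum_{i\in I}E_i\Big)\Big|_{\mathcal Z}.$$

*The K-class.* By transversality, $[\mathcal O_{\mathcal Z}]$ is the derived pullback under $\theta$ of the class of the diagonal. Let $\theta_0$ be the restriction of $\theta$ to $v=0$. Base change for the flat projection $\mathcal W\to S$ gives
$$[R\pi_*\mathcal O_{\mathcal Z}(-\Delta)]=\chi\Big(M\times\prod_iY_i,\ \theta_0^*[\mathcal O_{\rm diag}]\cdot\mathcal O\big(-D_I-\textstyle\sum_{i\in I}E_i\big)\Big).$$
Push forward along $\theta_0=\mathrm{ev}\times\prod_i\varphi_i$ and apply the projection formula. The result is
$$[R\pi_*\mathcal O_{\mathcal Z}(-\Delta)]=\langle a_0,\dots,a_n\rangle^I_d.\tag{8}$$

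*The nef and big divisor.* By Lemma 6 we have a morphism $Z\to S\times Q$, given by $(v,f,y)\mapsto(v,\kappa(f))$. It is injective on the dense open set $\mathcal Z\setminus\Theta$. Indeed, there $\kappa(f)$ determines $f$, and then $v$ and $f(p_i)$ determine $y_i$. Hence the pullback of the ample bundle $\mathcal O_Q(|I|)$ is nef and big over $S$ on every component of $Z$.

This pullback has the section
$$s=\prod_{i\in I}s_i\big(\sigma_i\circ g_i(v)^{-1}\big).$$
On $\mathcal Z$ we have $g_i(v)^{-1}f(p_i)=\varphi_i(y_i)$. So by Lemma 6 and (a), the zero set of $s$ is exactly $\Delta$. Apply Proposition 8 with $H=\operatorname{div}(s)$, and use (8). ∎

**Remark.** Non-equivariantly, (7) and (8) say that $(-1)^m\langle a_0,\dots,a_n\rangle_d^I$ is the rank of $\mathcal F$. This rank is $\dim H^0(\mathcal Z_v,\omega_{\mathcal Z_v}(\Delta_v))$ for a general fibre $\mathcal Z_v$. So each non-equivariant structure constant is, up to sign, a logarithmic geometric genus. This part of the argument does not use Hodge modules.

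## 6. Proofs of the theorems

**Proof of Theorems 1 and 2.** Let $(Y_0,E_0)$ be a Bott–Samelson resolution of $X_w$, with $G_0=B$. For $i\ge1$, let $(Y_i,E_i)$ be one of $X^{u_i}$, with $G_i=B^-$. Take
$$\Psi_0=\Psi_1=\varnothing,\qquad\Psi_2=\dots=\Psi_n=\Phi^+ .$$
Condition (a) is (5), and (c) is clear. Condition (b) holds because a negative root is missing only for $i=0$, and a positive root only for $i=1$. Also
$$m=\ell(w)+|d|+n-2-\sum_i\ell(u_i).$$
By (4) and Lemma 5, Proposition 9 with $I=\{0\}$ gives the assertion for $N$. With $I=\{1,2\}$ it gives the assertion for $\widetilde N$. The positivity conjecture follows from (2). ∎

**Example.** Let $X=\mathbb P^1$, $n=2$ and $u_1=u_2=s$, so that $S=\mathfrak g_\alpha$.

- For $d=0$ and $w=s$, the stack $\mathcal Z$ is the origin of $S$ and $\Delta$ is empty. The class (8) is $1-e^{-\alpha}$.
- For $d=1$ and $w$ the identity, we have $\mathcal Z\cong S$. The divisor $\Delta$ is the origin, where $p_1$ and $p_2$ lie on a contracted component. The class (8) is $e^{-\alpha}$.

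These agree with $\mathcal O^s\star\mathcal O^s=(1-e^{-\alpha})\mathcal O^s+e^{-\alpha}q$, which is the formula in [RTV, Appendix 3] with $e^{-\alpha}=z_2/z_1$.

**Proof of Corollary 3.** First use the Iwahori subgroup over $B^-$. Kato's theorem [Ka], in the form [CL, Theorem 1.1], says that
$$\mathcal O_{wt_\lambda}\mapsto q^\lambda\mathcal O^w$$
is a $K_T(\mathrm{pt})$-algebra homomorphism from the K-homology of the affine Grassmannian to $QK_T(G/B)[q_1^{-1},\dots,q_r^{-1}]$. Here $wt_\lambda$ runs over the minimal coset representatives in the affine Weyl group.

The images of the basis elements are linearly independent. So the coefficient of $\mathcal O_{wt_\nu}$ in $\mathcal O_{ut_\lambda}\cdot\mathcal O_{vt_\mu}$ is $N_{u,v}^{w,\nu-\lambda-\mu}$. We have $\ell(wt_\lambda)\equiv\ell(w)\pmod2$, and $|d|$ is even on $G/B$. Theorem 1 therefore gives the required sign, with variables $e^{-\alpha_i}-1$. Exchanging $B$ and $B^-$ gives the statement. ∎

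**Proof of Theorem 4.** We use the following known properties of the polynomials [LM, MNS, Sam].

- The expansion (3) is finite. It is homogeneous when $x,y,z$ have degree $1$, the $q_i$ have degree $2$, and $\mathsf b$ has degree $-1$.
- Put $\mathsf b=-1$ and $1-y_i=e^{-\epsilon_i}$, where the $\epsilon_i$ are the standard characters. For $w\in S_N$, the polynomial $\mathfrak G^q_w(x;y)$ then evaluates to $\mathcal O^w$ in $QK_T(GL_N/B)$. The $x_i$ are evaluated at elements built from $GL_N$-equivariant classes and the $q_j$.

Choose $c$ so large that all permutations in (3) lie in $S_c$ and all variables in (3) have index at most $c$. Take $N=2c$ and set $z_j=y_{c+j}$. This substitution loses no information.

Following Gao and Xiong [GX], let $\tau\in S_{2c}$ exchange $i$ and $c+i$ for all $i\le c$. Translation by $\tau$ induces a ring automorphism of $QK_T(GL_N/B)$. It fixes the $q_j$ and the $GL_N$-equivariant classes, and it permutes the $y_i$ by $\tau$. Hence $\mathfrak G^q_v(x;z)$ evaluates to $[\mathcal O_{\tau X^v}]$. By Lemma 5 and linearity,
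$$C^{w,d}_{u,v}\big|_{\mathsf b=-1}=\langle\xi_w,\mathcal O^u,[\mathcal O_{\tau X^v}]\rangle_d^{\{0\}}.$$

We apply Proposition 9 with $n=2$ and $I=\{0\}$. Take $(Y_0,E_0)$ and $G_0=B$ as before. Let $G_1$ and $G_2$ be the stabilizers of $X^u$ and $\tau X^v$, which are parabolic subgroups. Let $Y_1$ and $Y_2$ be equivariant resolutions of these varieties, whose exceptional loci are simple normal crossing divisors $E_1$ and $E_2$. By rational singularities, $a_1=\mathcal O^u$ and $a_2=[\mathcal O_{\tau X^v}]$. Put
$$\Psi_0=\Psi_1=\varnothing,\qquad\Psi_2=\{\epsilon_{c+j}-\epsilon_i:\ 1\le i,j\le c\}.$$

Call $\{1,\dots,c\}$ and $\{c+1,\dots,2c\}$ the first and second blocks. Since $s_iu>u$ for $i>c$, the roots of $G_1$ include all negative roots and all roots of the second block. The same holds for the stabilizer of $X^v$, whose conjugate by $\tau$ is $G_2$. Condition (b) follows from this table.

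| Roots | Supplied by |
|---|---|
| positive, first block | $G_0$, $G_2$ |
| negative, first block | $G_1$, $G_2$ |
| positive, second block | $G_0$, $G_1$ |
| negative, second block | $G_1$, $G_2$ |
| $\epsilon_i-\epsilon_{c+j}$ | $G_0$, $G_2$ |
| $\epsilon_{c+j}-\epsilon_i$ | $G_1$, $\Psi_2$ |

Conditions (a) and (c) are clear. Put $m=\ell(w)+|d|-\ell(u)-\ell(v)$. By Proposition 9 and total unimodularity, $(-1)^mC^{w,d}_{u,v}|_{\mathsf b=-1}$ is a sum of square-free monomials of degree at least $-m$ in the elements $e^{\epsilon_i-\epsilon_{c+j}}-1$.

These elements are the values at $\mathsf b=-1$ of $\mathsf b(z_j-y_i)/(1+\mathsf by_i)$. Since $C^{w,d}_{u,v}$ is homogeneous of degree $-m$, we obtain
$$C^{w,d}_{u,v}=\sum_{K\subset\{1,\dots,c\}^2,\ |K|\ge-m}n_K\,\mathsf b^{\,m+|K|}\prod_{(i,j)\in K}\frac{z_j-y_i}{1+\mathsf by_i},\qquad n_K\in\mathbb Z_{\ge0}.\qquad∎$$
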